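# Moduli of flat connections on Riemann surfaces and the rationality problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the moduli space of flat $SL_n(\mathbb C)$-connections on a surface of genus $g\ge2$ with one hole, the monodromy around the hole being a primitive $n$-th root of unity. (This is the twisted character variety.) We describe $M$ by graph connections, allowing each vertex to carry its own form of the gauge group. It is shown that $M$ is unirational, and that its unramified Brauer group is $\mathbb Z/p$ if $n$ is a power of a prime $p$ and zero otherwise. Hence in every prime power rank, starting with rank two, $M$ is not stably rational, although it is biholomorphic to a rational variety.

## 1. Introduction

The moduli space of flat connections with central monodromy around one hole has three algebraic models, parametrizing monodromy matrices, holomorphic connections and Higgs bundles [HT]. In the coprime case the last two are rational. Indeed, each contains a dense open bundle of affine spaces over the moduli space of stable bundles with fixed determinant, which is rational by King and Schofield [KS]. For the first model, $M$, the question of rationality has, as far as we know, remained open.

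The known results suggest a positive answer. The variety of $GL_n$-representations of a closed surface group is rational [RBC]. A generic $GL_n$-character variety contains a dense algebraic torus as soon as one local monodromy is regular semisimple, as Su proved [S1] by refining Mellit's cell decomposition [M]. Log Calabi–Yau compactifications of character varieties were constructed recently in [ArB, S2]. We show that the answer is nevertheless negative: *for every $g\ge2$ and every prime power $n\ge2$, the variety $M$ is unirational but not stably rational.*

We write flat connections and their Hamiltonian flows in the language of graph connections used by Fock and Rosly [FR], recalled in section 2. In section 3 we use the Poisson structure to prove unirationality and to bound the unramified Brauer group from above. In section 4 we construct a Brauer class by gluing two graphs, find its ramification, and obtain the exact answer (Proposition 5). The Appendix gives an arithmetic consequence.

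The obstruction we use is that of Artin and Mumford [AM]. Identifying two algebras over the function field of a Severi–Brauer variety is a device of Colliot-Thélène and Ojanguren [CO]. Chinburg, Reid and Stover [CRS] observed that the canonical quaternion algebra on a character curve of a knot extends over the points at infinity, and Proposition 4a is related to their observation.

We do not decide whether $M$ is rational when $n$ has two distinct prime factors. There we prove only that the Brauer obstruction vanishes. The case of trivial monodromy is not treated.

## 2. Graph connections and central simple algebras

Fix $g\ge2$, $n\ge2$ and a primitive $n$-th root of unity $\zeta$. Let $S$ be an oriented surface of genus $g$ with one hole, and choose a fat graph onto which it retracts. A graph connection assigns an element of $SL_n$ to each oriented edge. The gauge group has one factor for each vertex, and the quotient is the moduli space of flat connections on $S$, whichever graph was chosen.

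We need two graphs. The first has one vertex and $2g$ loops. It gives
$$
R=\Big\{(A_i,B_i)\in SL_n^{2g}\ :\ \prod_{i=1}^g[A_i,B_i]=\zeta\Big\},\qquad M=R/PGL_n , \tag{1}
$$
where $[A,B]=ABA^{-1}B^{-1}$. An invariant subspace of dimension $k$ would force $\zeta^k=1$, so every point of $R$ is irreducible. The map $R\to M$ is a principal $PGL_n$-bundle, and $M$ is a smooth connected affine variety of dimension $(2g-2)(n^2-1)$ (see [HT, HRV]).

The second graph has two vertices joined by an edge, which we call the *bridge*. The loops $A_1,B_1$ sit at the first vertex and the other loops at the second. If $h$ is the element on the bridge, the monodromy condition becomes
$$
[A_1,B_1]\cdot h\Big(\prod_{i\ge2}[A_i,B_i]\Big)h^{-1}=\zeta . \tag{2}
$$
Contracting the bridge conjugates the loops at the second vertex by $h$ and returns us to eq. (1). Scalars do not matter here, so $h$ may be any invertible element. Whenever we use this graph, we put $A_i=B_i=1$ for $i\geq 3$.

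In [FR] the space of graph connections receives a Poisson structure from a classical $r$-matrix chosen at each vertex. The induced bracket on the quotient is that of Atiyah and Bott, and $M$ is one of its symplectic leaves. We normalize the symplectic form by $\omega(a,b)=\int{\rm tr}(a\wedge b)$.

The bracket of gauge invariant functions is a sum over crossings of edges. This makes the flows of Goldman [G] explicit on a graph. Let $\varphi$ be a conjugation invariant function on an open subset of $SL_n$, and define $\nabla\varphi(C)\in\mathfrak{sl}_n$ by
$${\rm tr}(\nabla\varphi(C)\,\xi)=\tfrac{d}{d\tau}\varphi(Ce^{\tau\xi})\big|_{\tau=0}.$$
Up to the sign of time, the Hamiltonian flows of $\varphi(A_1)$ and of $\varphi([A_1,B_1])$ are, respectively,
$$
B_1\mapsto B_1\,e^{\tau\nabla\varphi(A_1)},\qquad\qquad h\mapsto e^{\tau\nabla\varphi([A_1,B_1])}\,h . \tag{3}
$$
The elements on all other edges are unchanged.

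Since the vertices have separate gauge groups, we may attach data to them independently, as [FR] does with $r$-matrices. We shall attach central simple algebras. For such an algebra $D$ of degree $n$ over a field $F\supset\mathbb C$, let $SL_1(D)$ be the group of elements of reduced norm one.

The bundle $R\to M$ defines an Azumaya algebra of degree $n$ on $M$ with tautological sections $A_i,B_i$. Denote its class by
$$\beta\in{\rm Br}(M),\qquad n\beta=0.$$
An $F$-point $x$ of $M$ therefore gives an algebra $D$ and a solution of eq. (1) in $SL_1(D)$. Conversely, such a solution becomes a point of $R$ over $\bar F$ whose orbit is Galois stable. It thus defines a point $x\in M(F)$. Since the solution generates $D$, we have $\beta(x)=[D]$.

We use the following standard facts. For (a)–(c) see [CS, GS].

(a) The Brauer group of a smooth connected variety in characteristic zero embeds in that of its function field.

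(b) For a smooth connected complex variety $X$, the *unramified Brauer group* ${\rm Br}_{nr}(X)$ consists of the classes over $\mathbb C(X)$ with zero residue at all discrete valuations trivial on $\mathbb C$. It equals ${\rm Br}(\bar X)\subset{\rm Br}(X)$ for any smooth projective compactification $\bar X$, and it vanishes if $X$ is stably rational. By properness of $\bar X$, the value of an unramified class at a point of $X(F)$ has zero residue at every discrete valuation of $F$ trivial on $\mathbb C$.

(c) (Amitsur.) If $E$ is the function field of the Severi–Brauer variety of $D$, the kernel of ${\rm Br}(F)\to{\rm Br}(E)$ is generated by $[D]$.

(d) (Witt, Nakayama; see [JW].) Let $\kappa$ have characteristic zero. Every class over $\kappa((t))$ is uniquely of the form $a_0+(\chi,t)$, where $a_0\in{\rm Br}(\kappa)$ and the character $\chi$ is its residue. If $L/\kappa$ is the cyclic extension defined by $\chi$, the index of the class is $[L:\kappa]\cdot{\rm ind}(a_0\otimes L)$.

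(e) (Thompson [T].) Over an infinite field $K$, every nonscalar element of $SL_k(K)$ is a commutator of two elements of $SL_k(K)$.

## 3. Poisson structure and the Brauer group

In this section we draw two consequences from the flows (3). Let $N\subset M$ be the set of unitary connections. It is a compact connected totally real submanifold of half the real dimension, so it is Zariski dense. It is also the moduli space of stable bundles of rank $n$ with fixed determinant of degree prime to $n$.

**Proposition 1.** *The variety $M$ is unirational.*

*Proof.* The mapping class group $\Gamma$ of $S$ acts on $R$. It is generated by finitely many nonseparating Dehn twists $T_j=\phi_jT\phi_j^{-1}$, where $T$ is the twist $B_1\mapsto B_1A_1$ and $\phi_j\in\Gamma$.

For a polynomial $P$ of degree less than $n$, consider the algebraic version of the first flow in (3):
$$
m_P:\ B_1\mapsto B_1\,P(A_1)^n/\det P(A_1).
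$$
It is defined wherever $\det P(A_1)\neq0$, and it is the identity for $P=1$. If $A_1$ has distinct eigenvalues, the factor $P(A_1)^n/\det P(A_1)$ runs through the whole centralizer of $A_1$ in $SL_n$. In particular it takes the value $A_1$.

By Pickrell and Xia [PX], $\Gamma$ acts ergodically on $N$ for the symplectic measure. So almost every point of $N$ has a dense orbit. Choose $x\in R$ over such a point, with the further property that the $A_1$-component of each $\phi_j^{-1}x$ has distinct eigenvalues. This last condition is Zariski open and nonempty.

Apply to $x$ any finite sequence of moves $\phi_jm_P\phi_j^{-1}$ with independent polynomials $P$. We get a rational map from an affine space to $R$, which takes the value $x$ when all the polynomials equal $1$. Among the closures of the images of these maps, choose one, $V$, of maximal dimension. It is irreducible, unirational and contains $x$.

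Appending one more move gives an irreducible variety containing $V$, hence $V$ itself. At a general point $y\in V$, the point $T_jy$ is the result of such a move. Thus $T_jV=V$ for all $j$, and $V$ contains the $\Gamma$-orbit of $x$. So $V$ dominates $M$. $\square$

For the next statement we recall some topology. By Atiyah and Bott [AB, §9], $N$ is simply connected, its cohomology is torsion free, and $H^2(N,\mathbb Z)\simeq\mathbb Z$ is generated by $n[\omega]/4\pi^2$. For this normalization see also [JK].

The same holds for $M$ in low degrees. Identify $M$ with the space of Higgs bundles, on which the squared norm of the Higgs field is a proper Morse–Bott function with minimum $N$ [H, HT]. Any other critical point is a chain $E_1\oplus\dots\oplus E_l$ with $l\ge2$, the Higgs field sending $E_i$ to $E_{i+1}$. The negative space of the Hessian there contains $H^1({\rm Hom}(E_1,E_l))$. Stability gives $\deg{\rm Hom}(E_1,E_l)<0$, so by Riemann–Roch this space has complex dimension at least $g$.

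Hence $M$ is obtained from $N$, up to homotopy, by attaching cells of dimension at least $4$. It follows that $H^3(M,\mathbb Z)$ is torsion free and
$$
H^2(M,\mathbb Z)=\mathbb Z\alpha,\qquad \alpha=n[\omega]/4\pi^2 . \tag{4}
$$

**Proposition 2.** *The $n$-torsion subgroup of ${\rm Br}(M)$ is cyclic and contains ${\rm Br}_{nr}(M)$.*

*Proof.* For every $k$, the Kummer sequence gives a surjection
$$H^2(M,\mathbb Z/k)\to{\rm Br}(M)[k].$$
The group on the left is generated by $\alpha$, which proves the first claim.

To prove the second, we exhibit a rational surface on which $\alpha$ has period $n$. Take distinct numbers $t_1,\dots,t_n$ with product $1$, and put
$$
t(\lambda)={\rm diag}(\lambda t_1,\ \lambda^{-1}t_2,\ t_3,\dots,t_n).
$$
By (e), there are matrices in $SL_n(\mathbb C(\lambda))$ with
$$[A_1,B_1]=t(\lambda),\qquad [A_2,B_2]=\zeta\,t(\lambda)^{-1}.$$
Put $h={\rm diag}(s,1,\dots,1)$ on the bridge. Then eq. (2) holds, and we obtain a morphism
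$$
\iota:\ U=(\mathbb C^*\setminus\text{finite set})\times\mathbb C^*\longrightarrow M
$$
with coordinates $\lambda,s$ on $U$.

Near a point where $t(\lambda)$ has distinct eigenvalues, let $\varphi$ be the logarithm of the eigenvalue close to $\lambda t_1$. Its gradient at $t(\lambda)$ is ${\rm diag}(1,0,\dots,0)-1/n$. By the second formula in (3), the field $s\,\partial_s$ is mapped to the Hamiltonian field of $\varphi([A_1,B_1])$. This Hamiltonian pulls back to $\log\lambda+{\rm const}$. Therefore
$$
\iota^*\omega=\pm\frac{d\lambda}{\lambda}\wedge\frac{ds}{s}.
$$
By eq. (4), $\iota^*\alpha$ has period $\pm n$ on a torus $|\lambda|={\rm const}$, $|s|=1$ contained in $U$.

Now let $\theta\in{\rm Br}_{nr}(M)$, and write it as the image of $j\alpha\in H^2(M,\mathbb Z/k)$. By (b), $\iota^*\theta$ is an unramified class on a rational surface, so it vanishes. Since ${\rm Pic}(U)=0$, the Kummer sequence gives $j\,\iota^*\alpha=0$ in $H^2(U,\mathbb Z/k)$. Evaluating on the torus, we find $jn\equiv0\pmod k$. Thus $n\theta=0$. $\square$

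## 4. Gluing and ramification

In this section we first find the order of $\beta$. We put different algebras at the two ends of the bridge, and then extend the ground field just enough for the bridge to exist.

**Proposition 3.** *The class $\beta$ has order $n$.*

*Proof.* It suffices to find a field $E\supset\mathbb C$ and a point of $M(E)$ whose algebra has order $n$.

Consider first a single vertex with two loops. Let $Z$ be the variety of irreducible pairs $(A,B)\in SL_n^2$ whose commutator has distinct eigenvalues, taken modulo conjugation. It is smooth and irreducible, and it carries an Azumaya algebra defined as in section 2.

This algebra has order $n$. Indeed, the symbol algebra $D=(a,b)_n$ over $\mathbb C(a,b)$ has order $n$, as its residue at $b=0$ shows. The group $SL_1(D)$ is Zariski dense in $SL_n$, since it contains all elements $d^n/{\rm Nrd}(d)$ with $d\in D^*$. So a general pair in $SL_1(D)$ gives a point of $Z$ with algebra $D$.

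Let $K$ be the function field of the space of characteristic polynomials of elements of $SL_n$. Map $Z$ to this space by the characteristic polynomial of $[A,B]$. By (e), the generic companion matrix is a commutator in $SL_n(K)$. The corresponding pair is absolutely irreducible, because no nonempty proper subset of the generic eigenvalues has product $1$.

Hence the generic fibre $Z_1$ of our map is a smooth irreducible $K$-variety with a $K$-point $o_1$ at which the algebra splits. Having a smooth rational point, $Z_1$ is geometrically irreducible. Using the characteristic polynomial of $\zeta[A,B]^{-1}$ instead, we get a second such $K$-variety $Z_2$ with a point $o_2$.

The product $Y=Z_1\times_KZ_2$ is smooth and irreducible. It carries two algebras $D_1,D_2$, with classes $\beta_1,\beta_2$. The restriction of $i\beta_1+j\beta_2$ to $Z_1\times o_2$ is $i\beta_1$, and its restriction to $o_1\times Z_2$ is $j\beta_2$. By (a), it follows that $\beta_1$ and $\beta_2$ generate a subgroup $(\mathbb Z/n)^2$ in the Brauer group of $F=K(Y)$.

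Let $E$ be the function field of the Severi–Brauer variety of $D_1\otimes D_2^{\rm op}$ over $F$. Over $E$ the two algebras become isomorphic to a single algebra $D$. By (c), only the multiples of $\beta_1-\beta_2$ are killed, so $D$ has order $n$. In particular it is a division algebra.

We now have pairs $(A_1,B_1)$ and $(A_2,B_2)$ in $SL_1(D)$ such that $[A_1,B_1]$ and $\zeta[A_2,B_2]^{-1}$ have the same separable reduced characteristic polynomial. By the Skolem–Noether theorem, there is $h\in D^*$ with
$$[A_1,B_1]=h\,\zeta[A_2,B_2]^{-1}h^{-1}.$$
This is eq. (2). Contracting the bridge gives the required point of $M(E)$. $\square$

Next we determine which residues $\beta$ can have.

**Proposition 4.** *a) Let $K=\kappa((t))$ with $\kappa\supset\mathbb C$, and let $x\in M(K)$. The order of the residue of $\beta(x)$ is a divisor of $n$ smaller than $n$.*

*b) Every divisor of $n$ smaller than $n$ occurs in this way.*

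*Proof.* a) Let $D$ be the algebra at $x$, and write $[D]=a_0+(\chi,t)$ as in (d). The order of $\chi$ divides $n$. Suppose that it equals $n$.

Since the index of $D$ is at most $n$, (d) shows that $L$ splits $a_0$. Thus $a_0=(\chi,u)$ for some $u\in\kappa^*$, and $D$ is the cyclic algebra $(\chi,ut)$. In other words, $D$ is the field of twisted Laurent series
$$
\sum_{i\ge i_0}l_iy^i,\qquad l_i\in L,\qquad yly^{-1}=\sigma(l),\qquad y^n=ut,
$$
where $\sigma$ generates ${\rm Gal}(L/\kappa)$.

The order of a series in $y$ equals the order of its reduced norm in $t$. So every element of $SL_1(D)$ has order zero, and taking the constant term is a homomorphism $SL_1(D)\to L^*$. As $L^*$ is commutative, a product of commutators in $SL_1(D)$ has constant term $1$. This contradicts eq. (1), since $\zeta\ne1$.

b) Let $n=km$ with $k\ge2$, and take $K=\mathbb C(a)((t))$. Let $\Delta$ be the symbol algebra with generators $w,y$ and relations
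$$w^m=a,\qquad y^m=t,\qquad ywy^{-1}=\varepsilon w,$$
where $\varepsilon$ is a primitive $m$-th root of unity. Its residue has order $m$.

Put $L=K(w)$ and $D={\rm Mat}_k(\Delta)$. The reduced norm on ${\rm Mat}_k(L)\subset D$ is $N_{L/K}\circ\det$, so $SL_k(L)\subset SL_1(D)$. Consider
$$
C_1={\rm diag}(w,w^{-1},1,\dots,1),\qquad C_2=\zeta C_1^{-1}.
$$
The determinant of $C_2$ over $L$ is $\zeta^k$, an $m$-th root of unity. Choose $j$ with $y^{-j}w^{-1}y^{j}=\zeta^{-k}w^{-1}$, and put $h={\rm diag}(y^j,1,\dots,1)$.

Then $C_1$ and $h^{-1}C_2h$ are nonscalar elements of $SL_k(L)$. By (e), they are commutators $[A_1,B_1]$ and $[A_2,B_2]$ in this group. With $h$ on the bridge, the left side of eq. (2) is $C_1C_2=\zeta$. We obtain a point of $M(K)$ with class $[\Delta]$. $\square$

We can now state the main result.

**Proposition 5.** *For all $g\ge2$ and $n\ge2$,*
$$
{\rm Br}_{nr}(M)\simeq\begin{cases}\mathbb Z/p, & \text{if $n$ is a power of a prime $p$,}\\[2pt] 0, & \text{otherwise.}\end{cases}
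$$
*In the first case the group is generated by $(n/p)\beta$, and $M$ is unirational but not stably rational.*

*Remark 1.* The Riemann–Hilbert correspondence identifies $M$, as a complex manifold, with the de Rham moduli space [HT], which is rational. For prime power $n$ these biholomorphic varieties are therefore not even stably birational. Moreover, for a smooth projective unirational variety the Brauer group is the torsion subgroup of $H^3$ [AM]. So every smooth projective model of $M$ has torsion $\mathbb Z/p$ in its third integral cohomology, whereas $H^3(M,\mathbb Z)$ has none.

*Remark 2.* Propositions 2 and 3 and eq. (4) show that $\beta$ generates the same subgroup of ${\rm Br}(M)$ as the class of $\omega/4\pi^2$ taken modulo integers. Thus the obstruction to rationality is carried by the periods of the symplectic form. On the moduli space of stable bundles of coprime rank and degree, the corresponding Brauer class is trivial, since a universal bundle exists there (see [BBGN]).

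*Remark 3.* The failure of stable rationality uses only Propositions 3 and 4a. Their proofs are algebraic and need only $\zeta\ne1$, provided that $M$ is replaced by the smooth variety of irreducible solutions of eq. (1). So for prime power $n$ and any $n$-th root of unity $\zeta\ne1$, the component containing the point constructed in Proposition 3 is not stably rational.

*Proof of Proposition 5.* By Propositions 2 and 3, the $n$-torsion of ${\rm Br}(M)$ is generated by $\beta$. So every unramified class has the form $j\beta$.

If $j\beta$ is unramified, then (b) and Proposition 4b show that $j$ is divisible by every divisor of $n$ smaller than $n$. Conversely, suppose that $j$ has this property. Apply Proposition 4a to the completion of $\mathbb C(M)$ at any discrete valuation trivial on $\mathbb C$. It shows that $j$ kills the residue of $\beta$ there, so $j\beta$ is unramified.

The least common multiple of the divisors of $n$ smaller than $n$ is $n/p$ if $n$ is a power of $p$, and is $n$ otherwise. Since $\beta$ has order $n$, this gives the stated group. The last assertion follows from (b) and Proposition 1. $\square$

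## Appendix. Rational points in rank two

For $n=2$ and $\zeta=-1$, the variety $M$ and its Azumaya algebra are defined over $\mathbb Q$. In this Appendix we show that $\beta$ obstructs weak approximation: *the set $M(\mathbb Q)$ is nonempty, but it is not dense in $M(\mathbb R)\times M(\mathbb Q_2)$.*

Brauer–Manin obstructions on Markoff surfaces, which are the relative character varieties of a one-holed torus, were studied in [LM, CWX]. In our case the obstructing class remains nonzero over $\mathbb C$, by Proposition 3.

Let $\ell$ be an odd prime, and let $D$ be the quaternion division algebra over $\mathbb Q_\ell$. Its elements of norm one are units of the maximal order, so reduction gives a homomorphism
$$
SL_1(D)\longrightarrow\mathbb F_{\ell^2}^{\,*}. \tag{A1}
$$
The image of $-1$ is nontrivial. Hence $-1$ is not a product of commutators in $SL_1(D)$, and $\beta$ vanishes at every point of $M(\mathbb Q_\ell)$.

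By Hilbert reciprocity, the local invariants at a rational point $x$ must then satisfy
$$
{\rm inv}_\infty\,\beta(x)+{\rm inv}_2\,\beta(x)=0. \tag{A2}
$$
Thus the algebra at a rational point is either split or the algebra of rational Hamilton quaternions.

Both cases occur. A quaternionic point $x_1$ is given by $A_1=i$, $B_1=j$, with all other loops equal to $1$. A split point $x_0$ is obtained by applying (e) over $\mathbb Q$ to $C={\rm diag}(2,\tfrac12)$ and to $-C^{-1}$.

The local invariants are locally constant on $M(\mathbb R)$ and on $M(\mathbb Q_2)$. So eq. (A2) fails on a whole neighbourhood of $(x_1,x_0)\in M(\mathbb R)\times M(\mathbb Q_2)$, and this neighbourhood contains no rational point. $\square$
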